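\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{tzc}{Trivial Zero Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
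\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\gr}{\mathfrak{r}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\Qb}{\overline{\Q}_p}
\newcommand{\Zb}{\overline{\Z}_p}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}

\title[Trivial zeros of Hilbert cusp forms]{The trivial zero conjecture for Hilbert cusp forms\\ at every critical point}
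\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the trivial zero conjecture for the $p$-adic $L$-function of a regularly and non-critically refined Hilbert cusp form, at all critical points and for zeros of any order. There is no condition on the totally real field, on the decomposition of $p$ in it, on the central character or on the residual representation.

We add to the $p$-adic $L$-function new variables, given by limits of tamely ramified characters. At the central point these give a short proof. At the near-central points, where the $\sL$-invariant is global, we use Eisenstein congruences on $\mathrm{U}(2,2)$ to show that the enlarged $p$-adic $L$-function is locally the determinant of a Selmer complex.
\end{abstract}

\maketitle

\section*{Introduction}

The values of a $p$-adic $L$-function differ from complex $L$-values by Euler factors at $p$, and these factors can vanish. For elliptic curves, Mazur, Tate and Teitelbaum \cite{MTT} predicted that the missing $L$-value then reappears in the derivative, multiplied by an $\sL$-invariant. Greenberg \cite{Gr} and Benois \cite{Be1} extended the prediction to general motives. We recall what it says for Hilbert cusp forms.

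Let $F$ be a totally real field and $\pi$ a cuspidal automorphic representation of $\GL_2(\A_F)$ of cohomological weight $(k,\sw)$. Let $\widetilde\pi=(\pi,\{\nu_v\}_{v\mid p})$ be a regular non-critical $p$-refinement in the sense of Barrera, Dimitrov and Jorza \cite[Def.~1.3, 2.12]{BDJ}, and let $\mathcal{L}_p(\widetilde\pi)$ be the distribution they attach to it. Fix a critical integer $r$ and a finite order Hecke character $\chi_0$ unramified outside $p\infty$. Put
\[
V=V_\pi(r)\otimes\chi_0,\qquad L_p(V,D,s)=\mathcal{L}_p(\widetilde\pi,\chi_0\cyc^{r-1}\langle\cdot\rangle_p^s),
\]
where $D=(D_v)_{v\mid p}$ is the collection of lines in the modules $D_{\mathrm{pst}}(V|_{\rG_{F_v}})$ given by the refinement. The interpolation formula reads $L_p(V,D,0)=\cE(V,D)L(V,0)/\Omega_V$. Here $\cE(V,D)$ is a product of linear Euler factors, and we include Gauss sums and other non-zero constants in the period $\Omega_V$. Let $E$ be the set of places at which one of these factors vanishes, let $e=|E|$, and let $\cE^+(V,D)$ be the product of the non-zero factors. One calls $D$ \emph{regular}, following Perrin-Riou, if each $D_v$ is complementary to $\mathrm{Fil}^0$ at every embedding of $F_v$.

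\begin{tzc}
If $D$ is regular, then $L_p(V,D,s)$ vanishes to order at least $e$ at $s=0$, and
\begin{equation}\tag{$*$}\label{eq:main}
L_p^{(e)}(V,D,0)=e!\cdot\sL(V,D)\cdot\cE^+(V,D)\cdot\frac{L(V,0)}{\Omega_V}.
\end{equation}
\end{tzc}

Put $\sw_0=\sw+2r-2$. By \cite[Prop.~4.4]{BDJ}, $E$ is empty except in two situations. At the \emph{central point} $\sw_0=0$, the places of $E$ are of Steinberg type and $\sL(V,D)$ is a product of local Fontaine--Mazur invariants. At the \emph{near-central points} $\sw_0=\pm1$, they are of principal series type. Then $\sL(V,D)$ is Benois's regulator of global cohomology classes, and its definition presupposes that a Bloch--Kato Selmer group vanishes (see Definition~\ref{def:L}).

\begin{maintheorem}[Theorems \ref{thm:central} and \ref{thm:near}]
The Trivial Zero Conjecture holds for every $F$, every prime $p$, every regular non-critical $\widetilde\pi$, and all $r$ and $\chi_0$. If $\sw_0=\pm1$ and $D$ is regular, then $\rH^1_f(F,V)=\rH^1_f(F,V^*(1))=0$, so the $\sL$-invariant is defined, and $L_p(V,D,s)$ has order exactly $e$ if and only if $\sL(V,D)\ne0$.
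\end{maintheorem}

The Main Theorem of \cite{BDJ} is the case of the central point of a self-dual $\pi$ which is Iwahori spherical above $p$. It followed work of Greenberg--Stevens \cite{GS}, Mok \cite{Mo} and Spie\ss{} \cite{Sp}; see also \cite{GP} for automorphic $\sL$-invariants in higher weight. At near-central points the closest published result is that of Benois \cite{Be2}, for $F=\Q$ and $p$ odd, where $e\le 1$. His proof rests on Kato's Euler system. We keep the hypotheses on $\widetilde\pi$ under which \cite{BDJ} defines the $p$-adic $L$-function, and we do not address the non-vanishing of $\sL(V,D)$.

We twist the family through $\widetilde\pi$ by limits of characters ramified at auxiliary primes. This gives a function $\LL$ in which the Frobenius elements above $p$ move independently. At the central point this freedom suffices. At near-central points there are four further steps.
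\begin{enumerate}[(i)]
\item (Lifting) Boundary forms on $\GU(2,2)$ extend to holomorphic forms whose denominators are bounded independently of the tame level.
\item (Congruences) In large weight, a zero of the twisted $L$-function forces one of four Selmer groups to be non-zero.
\item (Vanishing) Applying (ii) to zeros created by removing Euler factors, we show that a non-zero $L$-value forces the Selmer group to vanish.
\item (Comparison) By density of large weights, $\LL$ is a unit multiple of the determinant of a Selmer complex, whose leading term is Benois's regulator.
\end{enumerate}

Several ideas come from elsewhere. The near-central formula is an analogue of the Gross--Stark conjecture, which was proved by Eisenstein congruences in \cite{DDP,DKV}. In that abelian setting, equivariant statements are known to imply derivative formulas \cite{Bu,BBDS}. Our auxiliary primes are Sweeting's ultraprimes \cite{Sw}, which were combined with triangulations in \cite{LZ}. Klingen congruences on $\GU(2,2)$ are the tool of Skinner and Urban \cite{SU}; see \cite{KT} for vector-valued weights. The period in \S\ref{s:cong} is of the type studied in \cite{GPR,JZ}. The lattice argument follows Ribet and Wiles (compare \cite{BC}), and step (i) adapts an argument of Fujita \cite{Fu}. That congruences can replace an Euler system is a theme of Urban's work \cite{Ur}, and the primes in step (iii) are chosen as in \cite{MR}.

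\setcounter{section}{-1}
\section{Notations and conventions}

We use the conventions of \cite{BDJ}. Thus $d=[F:\Q]$, $S_p$ is the set of places above $p$, and $\Sigma=\bigsqcup_{v\in S_p}\Sigma_v$ is the set of embeddings of $F$. Uniformizers $\varpi_v$ correspond to geometric Frobenius elements, and $\psi$ is the standard additive character. We fix an isomorphism $\C\simeq\Qb$ and a finite extension $L/\Q_p$ with ring of integers $\cO$, which we enlarge freely.

If $\pi$ has weight $(k,\sw)$, its central character $\omega_\pi$ is $|\cdot|^{\sw}$ times a character of finite order. We put $V(\pi)=V_\pi(1)$, so that $L(V(\pi),0)=L(\pi,\frac12)$ and $V(\pi)^*(1)=V(\pi^\vee)$. This representation is odd, absolutely irreducible and pure of weight $-1-\sw$. We use local-global compatibility and the temperedness of $\pi$ at all finite places (see the references in \cite[\S4.1, \S5]{BDJ}). We call $\pi$ \emph{critical} if $|\sw|\le k_\sigma-2$ for all $\sigma$.

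For a Galois representation $W$, let $P_v(W)$ be the inverse of its local $L$-factor at $s=0$. If $P_v(W^*(1))\neq0$, then $\rH^1_f(F_v,W)$ consists of all classes when $v\nmid p$, and of all de Rham classes when $v\mid p$.

Fix an imaginary quadratic field $K_0\subset\C$ in which $p$ splits, with discriminant prime to that of $F$ and to the level used in \cite{BDJ} for $\widetilde\pi$. Let $K=FK_0$ and let $\eta$ be the quadratic character of $K/F$. Let $S$ be a finite set of finite places which generates the narrow class group and contains the divisors of $2p$, of that level and of the discriminant of $K$. We impose one more condition on $S$ in \S\ref{ss:period}.

\part{Tame twists and Eisenstein congruences}

\section{Limits of tame characters}

\subsection{Auxiliary primes}
Fix a non-principal ultrafilter on $\mathbb{N}$; limits in $n$ and the words ``almost all $n$'' refer to it. Let $\cG$ be the absolute Galois group of the ultrapower of $F$. A finite extension of the ultrapower is a sequence of extensions of $F$ of bounded degree, and $\cG$ surjects onto $\rG_F$.

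An \emph{auxiliary prime} is a sequence $\gq=(\gq_n)$ of primes of $F$ with $\Nm\gq_n\to1$ in $\Z_p$. Its decomposition group in $\cG$ is generated by a generator $\sigma_\gq$ of inertia and a Frobenius element, and we fix both. For a finite set $Q$ of auxiliary primes put $Q_n=\{\gq_n:\gq\in Q\}$. Let $\cG_Q$ be the quotient of $\cG$ given by the sequences of extensions unramified outside $S\cup Q_n\cup\infty$. The residual constituents of all our representations will come from $\rG_F$. We use four facts (compare \cite[\S2]{Sw}).

\begin{enumerate}
\item[(G1)] For finite $M$, the group $\rH^1(\cG_Q,M)$ is the ultraproduct of the groups $\rH^1(\rG_{F,S\cup Q_n},M)$, which have bounded order. Passing to the limit, the Greenberg--Wiles formula holds for representations of $\cG_Q$ over $L$. We write $\rH^1_f(W)$ for the Bloch--Kato Selmer group, with the unramified condition at auxiliary primes.

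\item[(G2)] The local invariants of a class in $\rH^2(\cG_Q,L(1))$ have sum zero, and the class vanishes if they all vanish. Indeed, both statements hold for $\rG_{F,S\cup Q_n}$ and $\mu_{p^m}$, since $S$ generates the class group. A cochain bounding a given cocycle is a homomorphism on a subgroup of bounded index, so it defines a cochain on $\cG_Q$. One lets $m\to\infty$ using the finiteness in (G1).

\item[(G3)] Every element of $\ker\cyc\subset\cG$ agrees, in any given countable family of finite quotients, with the Frobenius of an auxiliary prime outside $Q$. This follows from Chebotarev's theorem by a diagonal argument.

\item[(G4)] Let $\cG_Q$ act on a finite free module $\mathbf{T}$ over a power series ring over $\cO$, with maximal ideal $\mathfrak m$. The complexes $\mathrm{R}\Gamma_c(\rG_{F,S\cup Q_n},\mathbf{T}/\mathfrak m^i)$ are perfect of bounded rank. They therefore patch, together with the maps from the local complexes. So on a smaller closed polydisc one has Selmer complexes as in \cite{Po}, which are perfect, commute with base change and have the usual Euler characteristic. If the fibres of $\mathbf{T}$ have no invariants, the Selmer group at a point, or on an Artinian subscheme, is locally the kernel of a fixed matrix of analytic functions.
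\end{enumerate}

We record a consequence of (G4).
\begin{equation}\label{eq:arc}
\parbox{0.86\textwidth}{If the Selmer group is non-zero all along an arc $z+u^j\zeta+O(u^{j+1})$, then some non-zero class at $z$ extends to the first order deformation in the direction $\zeta$.}
\end{equation}
To see this, take a primitive vector in the kernel of the matrix over $L[[u]]$ and look at its coefficients of $u^0$ and $u^j$.

Let $\Xi_Q$ be the group of homomorphisms $\xi:\cG_Q\to\Z_p$ unramified at $S$. It is free of rank at most $|Q|$. Put $t_\gq(\xi)=\xi(\sigma_\gq)$ and $T_v(\xi)=\xi(\Frob_v)$. A \emph{tame character} is a character $\chi=\exp\xi$ with $\xi\in2p\,\Xi_Q\otimes\Zb$. If it is ramified at $\gq$, then $\chi(\sigma_\gq)$ has infinite order.

\subsection{Choice of primes}
Let $W$ be a representation of $\cG_Q$ which is a direct sum of tame twists of pure irreducible representations of $\rG_F$. An element of $\ker\cyc$ is \emph{generic for $W$} if none of its eigenvalues on $W$ is a root of unity. This is an open condition. We call $W$ \emph{admissible} if it has a generic element. An auxiliary prime outside $Q$ is generic if its Frobenius is. At such a prime the local cohomology of $W$, of $W^*(1)$ and of their small deformations vanishes.

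For example, $V(\pi)$ is admissible. Indeed, its restriction to $\ker\cyc$ is semisimple with determinant of finite order. Without a generic element it would have finite image. Then $V(\pi)$ would be potentially a sum of powers of $\cyc$, which is impossible for a pure representation with distinct Hodge--Tate weights.

Let $\cN\subset\ker\cyc$ be the subgroup fixing the $p$-power roots of all $(S\cup Q)$-units, and let $\cN_W$ be the kernel of its action on $W$.

\begin{lemma}\label{lem:kummer}
Let $W$ be admissible.
\begin{enumerate}[(i)]
\item $\cN$ contains a generic element.
\item The restriction map $\rH^1(\cG_Q,W)\to\Hom(\cN_W,W)$ is injective.
\item Given $(c_v)\in\Q_p^{S\cup Q}$, there are a generic prime $\gq$ and $\xi\in\Xi_{\{\gq\}}\otimes\Q_p$ with $t_\gq(\xi)\ne0$ and $T_v(\xi)=c_v$ for all $v\in S\cup Q$. If all $c_v$ vanish, such a $\xi$ exists for any $\gq$ with Frobenius in $\cN$.
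\end{enumerate}
\end{lemma}

\begin{proof}
(i) The group $\ker\cyc/\cN$ is a subgroup of a power of $\Z_p(1)$, while the Lie algebra of the image of $W$ is pure of weight $0$. Hence the image of $\cN$ in $\GL(W)$ is open in that of $\ker\cyc$, and it contains a power of a generic element.

(ii) The group $\cG/\cN_W$ is an extension of the image $H$ of $W\oplus\cyc$ by a subgroup of a power of $\Z_p(1)$. The Lie algebra of $H$ is reductive and acts semisimply on $W$ without invariants, so $\rH^1(H,W)=0$. Also $\Hom_H(\Z_p(1),W)=0$. Now apply inflation-restriction.

(iii) Let $U_n$ be the group of $(S\cup Q_n)$-units. The group $\rH^1(F(\mu_{p^m})/F,\mu_{p^m})$ has bounded exponent. So after scaling $(c_v)$ by a power of $p$, Kummer theory gives $\gamma\in\ker\cyc$ with Kummer character $u\mapsto-\sum c_v\ord_v(u)$. Replacing $\gamma$ by a power and multiplying it by the element from (i), we may assume it generic. Let $\gq$ have Frobenius $\gamma$. The sum of $\sum c_v\ord_v$ and the $p^m$-th power residue symbol at $\gq_n$ vanishes on $U_n$. Since $S$ generates the class group, it defines an idele class character. These characters converge to a multiple of the required $\xi$.
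\end{proof}

\subsection{Generic vanishing of Selmer groups}

\begin{lemma}\label{lem:heis}
Let $W$ be an absolutely irreducible summand of an admissible representation $W_1$. Suppose that $W\not\simeq W^*(1)$ and $\dim\rH^1_f(W)\le\dim\rH^1_f(W^*(1))$. Then there are a prime $\gq$ generic for $W_1$, and $\xi\in\Xi_{\{\gq\}}$ trivial on the decomposition groups at $S\cup Q$, such that $\rH^1_f(W\otimes\exp(u\xi))=0$ for all small $u\ne0$.
\end{lemma}

\begin{proof}
Let $A$ and $B$ be spaces of cocycles mapping isomorphically onto $\rH^1_f(W)$ and $\rH^1_f(W^*(1))$. By (G2) we can write $\alpha\cup\beta=dc_{\alpha,\beta}$, with $c_{\alpha,\beta}$ bilinear in $(\alpha,\beta)\in A\times B$. For a generic $\gamma\in\cN$ consider the bilinear form
\[
b_\gamma(\alpha,\beta)=c_{\alpha,\beta}(\gamma)+\langle\alpha(\gamma),\gamma(\gamma-1)^{-1}\beta(\gamma)\rangle .
\]

We first choose $\gamma$. By Lemma~\ref{lem:kummer}(ii), and because $W$ and $W^*(1)$ are absolutely irreducible and non-isomorphic, the image of $\cN_W$ spans $\Hom(A,W)\oplus\Hom(B,W^*(1))$. Multiplying $\gamma$ by a commutator of $g,h\in\cN_W$ adds
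\[
\pm\bigl(\langle\alpha(g),\beta(h)\rangle-\langle\alpha(h),\beta(g)\rangle\bigr)
\]
to $b_\gamma$. These forms span all bilinear forms on $A\times B$, so they generate a Zariski dense subgroup. As $\dim A\le\dim B$, we can choose $\gamma$, generic for $W_1$, such that $b_\gamma$ has no left kernel. Let $\gq$ have Frobenius $\gamma$ and take $\xi$ from Lemma~\ref{lem:kummer}(iii) with all $c_v=0$.

By \eqref{eq:arc} it suffices to show that $\alpha=0$ whenever $\alpha+u\alpha'$ is a Selmer cocycle for $W\otimes(1+u\xi)$ modulo $u^2$. In that case $d\alpha'=-\xi\cup\alpha$, so $\alpha'\cup\beta-\xi\cup c_{\alpha,\beta}$ is a $2$-cocycle with values in $L(1)$. Its invariants at $S\cup Q$ vanish, because there $\xi=0$ and $\alpha'$ lies in $\rH^1_f$. At $\gq$ we have $\beta=d\beta_0$ with $\beta_0=(\gamma-1)^{-1}\beta(\gamma)$. So there the cocycle is cohomologous to $-\xi\cup(c_{\alpha,\beta}+\alpha\cup\beta_0)$, whose invariant is a non-zero multiple of $t_\gq(\xi)b_\gamma(\alpha,\beta)$. By (G2) we get $b_\gamma(\alpha,\beta)=0$ for all $\beta$, hence $\alpha=0$.
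\end{proof}

\section{$L$-functions with tame variables}

\subsection{A single form}
Let $\Delta_n$ be the Galois group of the maximal abelian $p$-extension of $F$ unramified outside $Q_n$. For a character $\chi$ of $\Delta_n$ put
\[
\tau_n(\chi)=\prod_{v\in Q_n}\ \sum_{u\in(\cO_F/v)^\times}\chi_v(u)\psi_v(u/\varpi_v).
\]
This defines an element of $\Zb[\Delta_n]$ with augmentation $\pm1$, hence a unit. For critical $\pi$ define $\Theta_n(\pi)\in\Qb[\Delta_n]$ by
\[
\chi(\Theta_n(\pi))=\tau_n(\chi)L^{Q_n}(\pi\otimes\chi,\tfrac12)/\Omega_\pi ,
\]
where $\Omega_\pi$ is the Betti--Whittaker period and the superscript removes Euler factors.

The elements $\Theta_n(\pi)$ lie in $L[\Delta_n]$ and are bounded independently of $n$. To see this, let $a_v,s_v$ be the Hecke eigenvalues at $v\in Q_n$, let $q_v=\Nm v$, and apply to the cohomology class of the newform the operators
\begin{equation}\label{eq:deplete}
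\begin{pmatrix}1&\varpi_v^{-1}\\0&1\end{pmatrix}
\bigl(1-q_v^{-1}a_v\,g_v+q_v^{-1}s_v\,g_v^2\bigr),\qquad g_v=\begin{pmatrix}\varpi_v^{-1}&0\\0&1\end{pmatrix}.
\end{equation}
They preserve $p$-integral classes. They turn the spherical Kirillov function at $v$ into $\psi_v(\cdot/\varpi_v)$ times the characteristic function of the units. Now evaluate on the components of the automorphic cycle of \cite[\S3]{BDJ}, with its source replaced by the cover of level $Q_n$. These evaluations preserve lattices. By the unfolding in \cite[Prop.~4.1, Thm.~4.2]{BDJ} they give $\Theta_n(\pi)$, up to a constant and an element of $\Delta_n$.

A tame character $\chi$ is a limit of characters $\chi_n:\Delta_n\to(\cO/p^{m_n})^\times$ with $m_n\to\infty$. Put $\Theta_Q(\pi,\chi)=\lim\chi_n(\Theta_n(\pi))$. This is a bounded analytic function of $\chi$. It satisfies
\begin{align}
\Theta_Q(\pi,\chi)&=-P_\gq(V(\pi)\otimes\chi)\,\Theta_{Q\setminus\{\gq\}}(\pi,\chi)&&\text{if $\chi$ is unramified at $\gq$},\label{eq:euler}\\
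\Theta_Q(\pi,\chi)&=0\iff\Theta_Q(\pi^\vee,\chi^{-1})=0&&\text{if $\chi$ is ramified at all $\gq\in Q$}.\label{eq:fe}
\end{align}
The first relation is clear. For the second, multiply $\Theta_n(\pi)$ by $\prod_\gq(1-[\sigma_{\gq_n}])$, which kills the characters unramified at some $\gq_n$. On the remaining characters, the $\varepsilon$-factor in the functional equation is a constant independent of $n$ times a unit of $\Zb[\Delta_n]$.

\subsection{Families}\label{ss:family}
Return to the data $(\widetilde\pi,r,\chi_0)$ of the introduction, with $D$ regular. By \cite[Thm.~2.14]{BDJ}, $\widetilde\pi$ lies in a family $\widetilde\pi_{k'}$ of weights $(k',\sw)$. Let $\cU$ be a small polydisc with coordinates $y=(k',s)$ and centre $x=(k,0)$. Call $y$ \emph{classical} if its coordinates are integers, $y\equiv x\pmod{2(p-1)}$ and all $k'_\sigma\ge2$. For such $y$ put
\[
\pi_y=\pi_{k'}\otimes\chi_0|\cdot|^{r-1+s}.
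\]
It has weight $(k',\sw_y)$ with $\sw_y=\sw_0+2s$. Let $\omega_y$ be its central character and $\nu_{y,v}$ its refinement.

Let $\cX_Q$ be the product of $\cU$ with a small ball in $\Xi_Q\otimes L$. We write $z=(y,\xi)$ for its points, and $x$ also for the point $(x,0)$. It carries a family of representations $V_z$, with $V_z=V(\pi_y)\otimes\exp\xi$ for classical $y$ and $V_x=V$. Since $\widetilde\pi$ and $D$ are regular, near $x$ this family has a triangulation at each $v\in S_p$, with submodule $\cR(\delta_{1,v})$ and quotient $\cR(\delta_{2,v})$ (\cite[Thm.~6.3.13]{KPX}, \cite[Thm.~1.8]{Li}; compare \cite[\S5.3]{BDJ}). At a classical $y$ and $\xi=0$,
\begin{equation}\label{eq:delta}
\delta_{1,v}=\nu_{y,v}|\cdot|\prod_{\sigma\in\Sigma_v}\sigma^{(\sw_y+k'_\sigma)/2},\qquad
\delta_{2,v}=\omega_{y,v}\nu_{y,v}^{-1}\prod_{\sigma\in\Sigma_v}\sigma^{1+(\sw_y-k'_\sigma)/2}.
\end{equation}
Twisting by $\exp\xi$ multiplies both characters by $\exp(T_v\ord_v)$.

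For classical $y$ put
\[
\cE_{1,v}=1-\nu_{y,v}^{-1}(\varpi_v)\exp(-T_v),\qquad \cE_{2,v}=1-(\omega_{y,v}\nu_{y,v}^{-1})(\varpi_v)\exp(T_v).
\]
Either factor is replaced by $1$ if the character in it is ramified, and $\cE_{2,v}=1$ if $\pi_{y,v}$ is not a principal series.

\begin{proposition}\label{prop:LL}
There is an analytic function $\LL$ on $\cX_Q$ with the following properties.
\begin{enumerate}[(i)]
\item For $y=(k,s)$ one has $\LL(y,0)=L_p(V,D,s)\prod_{\gq\in Q}(-P_\gq(V_y))$.
\item If $y$ is classical and $\pi_y$ is critical, then $\LL(y,\xi)$ is a nowhere vanishing function of $\xi$ times $\Theta_Q(\pi_y,\exp\xi)\prod_{v\in S_p}\cE_{1,v}\cE_{2,v}$.
\item One has $\LL(x,\xi)=g(\xi)\prod_{v\in S_p}\cE_{1,v}\cE_{2,v}$, with $g$ analytic and $g(0)=\frac{L(V,0)}{\Omega_V}\prod_{\gq\in Q}(-P_\gq(V))$.
\end{enumerate}
There is also an analytic function $\LL'$ satisfying (ii) with $\pi_y\otimes\eta|\cdot|^{-\sw_0}$ in place of $\pi_y$.
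\end{proposition}

\begin{proof}
Apply the operators \eqref{eq:deplete} to the overconvergent eigenclass that defines the $p$-adic $L$-function of the family in \cite[\S4.2]{BDJ}; the functions $a_v,s_v$ are bounded by $1$. Evaluate as above and integrate $\chi_0\cyc^{r-1}\langle\cdot\rangle_p^s$. This gives an element of $\cO(\cU)[\Delta_n]$. The $p$-part of the level of the cycle and the radius of analyticity do not depend on $n$, and the evaluations preserve lattices. So these elements are uniformly bounded. They converge coefficientwise to a bounded power series, which defines $\LL$ after shrinking $\cU$.

The local integrals at $Q_n$ were described above, and those at $p$ are in \cite[Prop.~1.12]{BDJ}. With \cite[Thm.~4.7(i)]{BDJ} this gives (ii) and (iii). It also shows that $\LL(y,0)$ is the $p$-adic $L$-function of the family times $\prod(-P_\gq(V_y))$ at a Zariski dense set of $y$, which gives (i). For $\LL'$, apply \eqref{eq:deplete} also at each $v^c$ exactly dividing the conductor of $\eta$, with $\varpi_v^{-c}$ in the unipotent matrix, and multiply the integrand by $\eta\cyc^{-\sw_0}$.
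\end{proof}

\section{Lifting boundary forms on $\GU(2,2)$}

\subsection{Hermitian modular forms}
Let $G/F$ be the group of $g\in\GL_4(K)$ with $gJg^*=\mu(g)J$, where $J=\left(\begin{smallmatrix}0&-1_2\\1_2&0\end{smallmatrix}\right)$, and let $G^1$ be its derived group. It acts on row vectors. The trace form is perfect on the lattice $\Lambda=\cO_K^2\oplus(\mathfrak d_K^{-1})^2$. Let $P$ be the stabilizer of the line through $v_0=(0,0,0,1)$. For $\gamma\in P$ write $v_0\gamma=\lambda v_0$, and let $h(\gamma)\in\GU(1,1)$ be $\bar\lambda^{-1}$ times the action of $\gamma$ on $v_0^\perp/Kv_0$.

Let $a\in\Z_{\ge0}^\Sigma$ and $b\in\Z$. A \emph{form of weight $(a,b)$} is a function $\Phi(Z,g;u,u')$ which is holomorphic in $Z=(Z_\sigma)$ on the product of Hermitian upper half spaces, smooth in $g\in G(\A_f)$, and polynomial of bidegree $(a_\sigma,a_\sigma)$ in the row vectors $u_\sigma,u'_\sigma\in\C^2$. It is required to satisfy
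\[
\Phi(\gamma Z,\gamma g;u,u')=\mu(\gamma)^{-a-b}\det(CZ+D)^b\,\Phi\bigl(Z,g;u(CZ+D),u'(\bar C\,{}^tZ+\bar D)\bigr)
\]
for $\gamma=\left(\begin{smallmatrix}*&*\\C&D\end{smallmatrix}\right)\in G(F)^+$. Products are taken over the embeddings of $K$ which are the identity on $K_0$.

The limit of $\Phi$ at $Z=\mathrm{diag}(\tau,i\infty)$ has the shape $f(\tau,g)(u_1u'_1)^a$, and we put $\partial\Phi=f$. It is a \emph{boundary form}: for $\gamma\in P(F)^+$ with $h=h(\gamma)=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)$,
\[
f(h\tau,\gamma g)=\mu(h)^{-a-b}(c\tau+d)^{a+b}(\bar c\tau+\bar d)^af(\tau,g).
\]
At a deep enough level, a boundary form is a finite collection of Hilbert modular forms of weight $b+2a$. The kernel of $\partial$ is the space of cusp forms. If $f$ is cuspidal and $b>6$, the Klingen series $\Eis(f)$, obtained by summing $f(Z_{11},g)(u_1u'_1)^a$ over $P(F)^+\backslash G(F)^+$, converges absolutely and $\partial\Eis(f)=f$.

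Let $\|\Phi\|$ be the supremum of the $p$-adic absolute values of the Fourier coefficients of $\Phi(\cdot,g)$ over all $g\in G(\A_f^p)$. It is finite, because Fourier expansions are values on Mumford families \cite{Lan}, and these are defined over rings of integral power series. It is invariant under $G(\A_f^p)$. We use the same notions for $G^1$.

For $\mathbf{x}=v_0g$, let $I(\mathbf{x})$ be the smallest fractional ideal of $K$ with $\mathbf{x}\in I(\mathbf{x})\widehat\Lambda$. Let $\gn\subset\cO_F$ be prime to $p$. A \emph{multiplier of level $\gn$} is a function $\varepsilon:G(\A_f)\to\Zb$ which depends only on the orbit under $F^\times_+\times K^\times$ of
\[
\bigl(\mu(g)\bmod U(\gn),\ I(\mathbf{x}),\ \mathbf{x}\bmod\gn I(\mathbf{x})\widehat\Lambda\bigr),
\]
where $U(\gn)$ is the group of unit ideles congruent to $1$ modulo $\gn$. If $f$ is a boundary form, so is $\varepsilon f$.

Let $\bK$ be an open subgroup of the stabilizer of $\widehat\Lambda$, equal to it outside $S$. Let $\bK(\gn)$ be its principal congruence subgroup of level $\gn$.

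\begin{proposition}\label{prop:lift}
There is an integer $b_0(a,\bK)>6$ with the following property. Let $f$ be a cuspidal boundary form of level $\bK$ and weight $(a,b)$ with $b\ge b_0$. Then there is a constant $C$ such that, for every multiplier $\varepsilon$ of level $\gn$ prime to $S$, one has $\varepsilon f=\partial\Phi$ for a form $\Phi$ of level $\bK(\gn)$ with $\|\Phi\|\le C$.
\end{proposition}

The proof occupies the rest of this section. Call a boundary form $f$ on $G^1$ \emph{liftable} if there are $C$ and $\gn_0$ such that, for every $\gn$ prime to $p$ and every multiplier $\varepsilon$ of level $\gn$, we have $\varepsilon f=\partial\Phi$ with $\|\Phi\|\le C$, where $\Phi$ has level $\gn\gn_0$ away from $p$ and a fixed level at $p$. Liftable forms constitute a vector space which is stable under $G^1(\A_f^p)$ and under multipliers.

\subsection{A uniform vanishing theorem}
Fix $N_0\ge3$ prime to $p$. Let $\cA/\cO$ be a smooth projective toroidal compactification of the Siegel variety of genus $4d$ and level $N_0$, with normal crossings boundary $\cD$ \cite[IV.6.7, V.5.8]{FC}. The Hodge line bundle $\omega$ is semi-ample. There is an ample bundle $\cB=\omega^c(-\cD')$ with $\cD'$ effective and supported on $\cD$.

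A \emph{tame cover} $\varphi:\cA'\to\cA$ is the normalization of $\cA$ in a finite \'etale cover of $\cA\setminus\cD$. By Abhyankar's lemma it is Kummer \'etale. Thus $\varphi$ is finite flat, $\cA'$ is locally toric over $\cO$, and its logarithmic differentials $\Omega^q$ are pulled back from $\cA$.

\begin{lemma}\label{lem:fujita}
Let $\cF$ be an $\cO$-flat coherent sheaf on $\cA$. There is $l_0$ such that $\rH^1(\cA',\varphi^*(\cF\otimes\cB^l\otimes\omega^j))=0$ for all tame covers, all $l\ge l_0$ and all $j\ge0$.
\end{lemma}

\begin{proof}
By Nakayama's lemma we may work on the geometric special fibre, of dimension $m$ say. We prove the statement for all coherent sheaves and all degrees $\ge i$, by descending induction on $i\ge1$. Assume it in degrees $>i$ and put $\mathcal M=\varphi^*(\cB^l\otimes\omega^j)$.

The complex $\mathrm{Fr}_*\Omega^\bullet\otimes\mathcal M$ has terms $\mathrm{Fr}_*(\Omega^q\otimes\mathcal M^p)$. By the logarithmic Cartier isomorphism \cite[Thm.~4.12]{Ka}, its cohomology sheaves are $\Omega^q\otimes\mathcal M$. Once $l$ exceeds a bound independent of $\varphi$ and $j$, none of these sheaves has cohomology in degrees $>i$. By induction on $q$, neither do the sheaves of cycles and boundaries. Hence the Cartier map $\rH^i(\Omega^m\otimes\mathcal M^p)\to\rH^i(\Omega^m\otimes\mathcal M)$ is surjective. Iterating and applying Serre vanishing on $\cA'$, we get $\rH^i(\Omega^m\otimes\mathcal M)=0$.

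Any $\cF$ is a quotient of a sum of sheaves $\Omega^m\otimes\cB^{-l'}$. Since $\varphi$ is flat, the induction hypothesis for the kernel finishes the proof.
\end{proof}

\subsection{Scalar forms}

\begin{lemma}\label{lem:scalar}
There are finitely many liftable cuspidal boundary forms on $G^1$, of a common weight $(0,b_1)$, with no common zero.
\end{lemma}

\begin{proof}
The connected Shimura variety of $G^1$ of level $N_0$ is finite over the Siegel variety. Let $X$ be the normalization of $\cA$ in it. The action of $\cO_K$ extends to the semi-abelian scheme over $X$ \cite[I.2.7]{FC}. So the character group $\mathbf{X}$ of its toric part is a constructible sheaf of $\cO_K$-modules, of rank $1$ or $2$ on the boundary.

Since $\omega$ is ample on the minimal compactification of the Siegel variety, there are sections $g$ of a power of $\omega$ whose common zero set in $X$ is the locus of rank $2$. It suffices to show that the boundary of every large power of such a $g$ is liftable.

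Let $l=l_0$ be given by Lemma~\ref{lem:fujita} for the direct image of $\cO_X(-\cD)$. Let $Z\subset X$ be the pullback of $\cD+l\cD'$, and let $Z^\circ\subset Z$ be the locus where $g\neq0$. On $Z^\circ$ the sheaf $\mathbf{X}$ is locally constant of rank $1$.

Let $\varepsilon$ have level $\gn$ and put $N=\Nm\gn$. Let $\cA'$ be the tame cover classifying $8d$-tuples of $N$-torsion points, and put $Y=X\times_{\cA}\cA'$. Generators of $\gn^{-1}\Lambda/\Lambda$ identify our Shimura variety with level $\gn$ added with a component of the interior of $Y_{\Qb}$. The Weil pairing with the toric part turns the torsion points into sections $s_i$ of $\mathbf{X}/N$ over $Y$. At the cusp of an isotropic line $\mathfrak l$, the datum $(\mathbf{X},(s_i))$ is equivalent to the $\cO_K$-module $\mathfrak l\cap\Lambda$ with its map to $\Lambda/\gn\Lambda$. So $\varepsilon$ is a function of the isomorphism class of $(\mathbf{X},(s_i))$. Extending it by zero to the other classes, we get a locally constant function $\varepsilon$ on $Y_{Z^\circ}$.

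We claim that $g^{2m}\varepsilon$ extends to $Y_Z$ for some $m$ independent of $\gn$ and $\varepsilon$. For a prime $\ell\neq p$, the direct image of $\Z/\ell$ under $Z^\circ\to Z$ is constructible. Hence there is $m$ such that, for every strict local ring $R$ of $Z$, each idempotent of $R[1/g]$ lies in $g^{-m}R$. We also take $m$ so large that $g^m$ kills the $g$-power torsion of $\cO_Z$.

Let $R'$ be a strict local ring of $Y_Z$ over $R$. The sections $s_i$ over $R'$ are determined by their values at the closed point, so they are pulled back from sections of $\mathbf{X}/N$ over $R$. Therefore $\varepsilon$ is pulled back from a $\Zb$-linear combination of idempotents of $R[1/g]$, and $g^m\varepsilon$ lifts to $R'$. By flatness, two lifts agree after multiplication by $g^m$. So the lifts of $g^{2m}\varepsilon$ glue, proving the claim.

By Lemma~\ref{lem:fujita}, for all $m'$ beyond a fixed bound the section $g^{m'}\varepsilon$ on $Y_Z$ extends to $Y$. The extension is a form with boundary $\varepsilon\,\partial g^{m'}$. Its norm is at most $1$, since Mumford families are points of $Y$.
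\end{proof}

\subsection{Proof of Proposition~\ref{prop:lift}}
We first show that, at a fixed deep level on $G^1$ and for large $b$, every cuspidal boundary form of weight $(a,b)$ is liftable. Let $g_j$ be the forms of Lemma~\ref{lem:scalar}. Let $\mathcal I$ be the space of sums $\sum g_jf_j$ with $f_j$ cuspidal of weight $(a,b-b_1)$. These sums are liftable: multiply a lift of $\varepsilon g_j$ by $\Eis(f_j)$.

Consider the minimal compactifications of the Hilbert varieties in the boundary. The $g_j$ generate a subsheaf of finite colength in the sheaf of cusp forms of weight $2a$. The quotient is supported at the cusps, where the completed stalks are modules of formal Fourier expansions. So Serre's theorem gives a constant $C_0$ for which the following hold when $b$ is large.
\begin{enumerate}[(a)]
\item $\mathcal I$ contains every cusp form whose coefficients $c(n)$ vanish for $\Nm n\le C_0$ at all cusps.
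\item The coefficients on any fixed finite set of unit orbits of indices can be prescribed arbitrarily.
\end{enumerate}

Choose a totally positive prime element $\ell$, congruent to $1$ modulo a high power of $p$ and of the level, with $\Nm(\ell^2n)>C_0$ for every index $n$. Let $H$ be the Hecke operator of $\mathrm{diag}(\ell,\ell^{-1})\in\SL_2$ on each Hilbert variety, and let $\gamma_i\in\SL_2(F_\ell)\subset P(F_\ell)$ be its coset representatives.

The operator $H$ preserves liftability. Indeed, $Hf$ agrees with the sum of the right translates of $f$ by the $\gamma_i$ on the set where $g_\ell$ lies in a small neighbourhood of the base point of $P\backslash G(F_\ell)$. Translates of this neighbourhood by the maximal compact subgroup cover $P\backslash G(F_\ell)$, and a locally constant partition of unity consists of multipliers.

The $n$-th coefficient of $Hf'$ is a non-zero multiple of $c'(\ell^2n)$ plus multiples of $c'(n)$ and $c'(n/\ell^2)$, where $c'$ denotes the coefficients of $f'$. So by (a) and (b), for any cuspidal $f$ there is $f'\in\mathcal I$ with $f-Hf'\in\mathcal I$. Hence $f$ is liftable.

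We now pass to $G$. The components of level $\bK(\gn)$ are represented by elements $g_i\kappa$, where $g_i\in G(\A_f^p)$ runs over a fixed finite set and $\kappa\in\bK$ is supported at $\gn$. On such a component we lift the restriction of $\varepsilon(\cdot\,g_i\kappa)f(\cdot\,g_i)$ to $G^1$, and we average over the arithmetic group of the component. Central units act trivially. Modulo them, the average is over a bounded number of cosets, because $\cO_F^\times$ is finitely generated. Finally, a $p$-integral element of $G(F)^+$ is a product of $p$-integral elements of $G^1(F)$ and of the diagonal torus, so the norms remain bounded. \qed

\section{Eisenstein congruences}\label{s:cong}

In this section and the next, $\pi$ has weight $(k,\sw)$ with
\begin{equation}\label{eq:weights}
\sw=b-2,\qquad k_\sigma=b+2a_\sigma,\qquad a_\sigma\ge1,\qquad b\ge b_0(a,\bK).
\end{equation}
Its conductor divides a fixed ideal supported in $S$. The level $\bK$ is chosen below and depends only on this ideal and on $S$.

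\subsection{A period of the Klingen series}\label{ss:period}
Choose a Hecke character $\kappa$ of $K$ of infinity type $\bar z^{\,b}$ which extends the central character of $\pi\otimes\eta|\cdot|$. For some $m>0$ there is an unramified Hecke character of type $\bar z^{\,m}$ extending $|\cdot|^m$. So we can take the conductor of $\kappa$ bounded independently of $\pi$, and we assume that $S$ contains its divisors.

Using $\kappa$, extend $\pi\otimes\eta|\cdot|$ to $\GU(1,1)(\A_F)=\GL_2(\A_F)\A_K^\times$, and pull it back to $P$ by $h$. The holomorphic vectors in the unnormalized induction of this representation are cuspidal boundary forms of weight $(a,b)$. The corresponding normalized inducing representation is $\pi\otimes\eta|\cdot|^{-1/2}$.

Let $\mathsf N$ be the unipotent radical of the Siegel parabolic. Let $B^\times$ be the group of invertible matrices $\beta=\left(\begin{smallmatrix}s&t\\-\bar t&\bar s\end{smallmatrix}\right)$, embedded in $G$ as $\mathrm{diag}(\beta,\beta)$; it is the unit group of a totally definite quaternion algebra. Let $w_0$ be the Weyl element in the coordinates $2$ and $4$, so that $v_0w_0=(0,1,0,0)$. The group $B^\times\mathsf N$ has two rational orbits on $P\backslash G$. The open one is that of $w_0$. Its stabilizer is $K^\times\mathsf N_0$, where $K^\times\subset B^\times$ is the diagonal torus. The map $\gamma\mapsto h(w_0\gamma w_0^{-1})$ is trivial on $K^\times$ and identifies $\mathsf N_0$ with the upper unipotent group of $\GL_2$.

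Let $f$ be the following vector in the induction. It is spherical outside $S$. At $v\in S$ it is supported on $Pw_0C_v$ and constant on $w_0C_v$, where $C_v$ is a small compact open subgroup of $B_v^\times\mathsf N(F_v)$. Its value there is a translate of the new vector whose Whittaker function is non-zero at $1$. The level $\bK$ of $f$ can be taken to depend only on the bounds for the conductors.

For a character $\chi$ of $\Delta_n$ define a multiplier $\varepsilon_\chi=\prod_v\varepsilon_{\chi,v}$ of level $Q_n$. With $\mathbf{x}=v_0g$, put $\varepsilon_{\chi,v}(g)=\chi_v(\mu(g)/\Nm_{K/F}I(\mathbf{x}))$ for $v\notin Q_n$. For $v\in Q_n$ put $\varepsilon_{\chi,v}(g)=\chi_v(\mu(g)/\Nm_{K/F}x_2)$ if $\mathbf{x}\equiv(0,x_2,0,0)$ modulo $vI(\mathbf{x})$, and $0$ otherwise. Then $\varepsilon_\chi f$ belongs to the induction of the twist by $\chi$. The $\varepsilon_\chi$ are the specializations of a single function $\varepsilon_n$ with values in $\Delta_n\cup\{0\}$.

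Let $\Phi$ be a form on which $\A_F^\times$ acts trivially. Apply the operator $\prod_\sigma(\partial_{u_1}\partial_{u_1'}+\partial_{u_2}\partial_{u_2'})^{a_\sigma}$ to the Fourier coefficient of index $1_2$ of $\Phi(\cdot,\beta)$. The result is a function on $B^\times(F)\A_{F,f}^\times\backslash B^\times(\A_f)$, and we let $\cP(\Phi)$ be its integral. We fix the Haar measure away from $Q_n$. At $v\in Q_n$ we give volume $1$ to the group generated by $\cO_{K,v}^\times$ and the first congruence subgroup; this group fixes $\varepsilon_\chi f$.

For forms of level $\bK(Q_n)$ fixed by these groups, $\cP$ is a finite sum whose weights have bounded denominators. By weak approximation its points can be chosen trivial at $p$. Hence
\begin{equation}\label{eq:Pbound}
|\cP(\Phi)|\le C\|\Phi\|,\qquad\text{with $C$ independent of $n$.}
\end{equation}

\begin{proposition}\label{prop:period}
There are $c\in\C^\times$ independent of $n$, and $\gamma_n\in\Delta_n$, such that for all $\chi$
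\[
\cP(\Eis(\varepsilon_\chi f))=c\,\chi(\gamma_n)\prod_{v\in Q_n}q_v^{-3}\cdot
\frac{L^{S\cup Q_n}(\pi\otimes\eta\chi,-\frac12)}{L^{S\cup Q_n}(\pi\otimes\chi,\frac12)\,L^{S\cup Q_n}(\omega_\pi\chi^2,0)}.
\]
\end{proposition}

\begin{proof}
The closed orbit contributes only to singular Fourier coefficients. The open orbit unfolds to the volume of $K^\times\A_F^\times\backslash\A_K^\times$, which does not depend on $n$, times a product of local integrals of Whittaker functions over $K^\times\mathsf N_0\backslash B^\times\mathsf N$. At $v\in S$ the local integral is a non-zero constant times $\varepsilon_{\chi,v}(w_0)$. At $v\in Q_n$ the integrand is the characteristic function of one residue class of the orbit, whose volume is $q_v^{-3}$. The other finite places are treated in Lemma~\ref{lem:unr}.

At a real place, write $\mathbf e(\tau)=\exp(2\pi i\tau)$ and $a=a_\sigma$. We have $(w_0Z)_{11}=Z_{11}-Z_{12}Z_{21}/Z_{22}$, and $w_0$ replaces $u_1u_1'$ by $(u_1-u_2Z_{21}/Z_{22})(u'_1-u'_2Z_{12}/Z_{22})$. So the integral is a non-zero multiple of
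\[
\int_{\mathrm{Im}\,\tau=1}\int_{\C}\tau^{-b}\bigl(1+|\zeta|^2/\tau^2\bigr)^a\,\mathbf e\bigl(-\tau-|\zeta|^2/\tau\bigr)\,d\zeta\,d\tau .
\]
Expand the binomial, and use $\int_\C|\zeta|^{2j}\mathbf e(-|\zeta|^2/\tau)d\zeta=\pi j!(\tau/2\pi i)^{j+1}$ and $\int\tau^{-m}\mathbf e(-\tau)d\tau=(-2\pi i)^m/(m-1)!$. We obtain a non-zero multiple of
\[
\sum_{j=0}^a(-1)^j\binom aj\frac{j!\,(b-3)!}{(b+j-2)!}=\int_0^1(1-t)^{a+b-3}dt\ne0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:unr}
Let $v\notin S\cup Q_n$. Write $q=q_v$, $\varpi=\varpi_v$ and $\eta=\eta(\varpi)$, and let $\alpha,\beta$ be the Satake parameters of the normalized inducing representation. The local integral equals
\[
\frac{(1-\eta\alpha/q)(1-\eta\beta/q)(1-\alpha\beta/q)}{(1-\alpha)(1-\beta)}.
\]
\end{lemma}

\begin{proof}
The subgroup $\{\det=\mu^2\}$ of $G$ acts through $\mu^{-1}\wedge^2$ on a six-dimensional quadratic space with discriminant character $\eta$. This identifies $P\backslash G$ with the variety of isotropic planes, and $h$ with the action on the plane. Write the unimodular lattice as $\cO_ve_+\oplus M\oplus\cO_ve_-$, with quadratic form $ye_++m+se_-\mapsto ys+\mathsf q(m)$. Then $\mathsf N$ is the unipotent radical of the stabilizer of $e_+$. Its character is $m\mapsto\psi\langle m,t\rangle$ for some $t\in M$ with $\mathsf q(t)$ a unit, and $B^\times/F^\times$ is the stabilizer of $t$ in $\mathrm{SO}(M)$.

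For a basis $x_l=y_le_++m_l+s_le_-$ $(l=1,2)$ of an isotropic direct summand, put
\[
A(x)=\begin{pmatrix}\langle m_1,t\rangle&\langle m_2,t\rangle\\ s_1&s_2\end{pmatrix}.
\]
The group $B^\times\mathsf N$ multiplies $A$ on the left by unipotent matrices, through its character. The open orbit is $\{\det A\ne0\}$, with invariant measure $|\det A|^{-3}dx$, where $dx$ is the Gelfand--Leray measure. Since the modulus character of $P$ is $|\det|^3$, our integral is $\int\mathrm{Wh}(A(x))|\det A(x)|^{-3/2}dx$. Here $\mathrm{Wh}$ is the spherical Whittaker function, and the measure is scaled so that $\{|\det A|=1\}$ has volume $1$.

By $\GL_2(\cO_v)$-invariance we may take $(s_1,s_2)=(0,\varpi^j)$. Solving for $y_1,y_2$ gives a Jacobian $q^{2j}$, which cancels the relative measure $q^{-2j}$ of these pairs. So the integral is
\[
\sum_{i\ge j\ge0}c_{ij}(\alpha\beta)^j\sum_{l=0}^{i-j}\alpha^l\beta^{i-j-l},\qquad
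c_{ij}=\frac{q^{i+2j}}{\rho_0}\iint\psi\bigl(\langle m_2,t\rangle/\varpi^j\bigr)\,dm_1\,dm_2 .
\]
The domain is defined by $\mathsf q(m_1)=0$, $\ord\langle m_1,t\rangle=i$, $\langle m_1,m_2\rangle\equiv\mathsf q(m_2)\equiv0\pmod{\varpi^j}$, and the independence of $x_1,x_2$ modulo $\varpi$. We write $\rho_i$ for the volume of the primitive $m_1$ satisfying the first two conditions. Counting points modulo $\varpi$ gives $\rho_0=(1-1/q)(1+\eta/q)$ and $\rho_i=\rho_0(1-\eta/q)q^{-i}$ for $i\ge1$.

\emph{Case 1: $m_1$ is primitive.} Without the independence condition, the integral over $m_2$ reduces to a sum over $m_1^\perp/m_1\simeq\cO_{K,v}$. It equals
\[
g_j=q^{-3j}\sum_{u\in\cO_{K,v}/\varpi^j,\ \Nm u=0}\psi(\Tr u/\varpi^j).
\]
Thus $g_0=1$, $g_1=-\eta q^{-3}$ and $g_j=0$ for $j\ge2$. For $j\ge1$, the dependent pairs are $x_2=cx_1+\varpi x_2'$ with $c$ modulo $\varpi$, and they contribute $q^{-3}g_{j-1}$, which we subtract. So this case contributes $1$ to $c_{00}$. For $i\ge1$ it contributes $1-\eta/q$ times $1$, $-(1+\eta)/q$, $\eta/q^2$ for $j=0,1,2$ respectively, and nothing for $j\ge3$.

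\emph{Case 2: $m_1=\varpi^lm$ with $m$ primitive and $l\ge1$.} Independence now means that $m_2$ is primitive and $\ord\langle m_1,m_2\rangle=j$. Suppose $j\ge2$. The domain is stable under $m_2\mapsto m_2+\varpi^{j-1}u$, where modulo $\varpi$ the vector $u$ is orthogonal to $m_2$, and also to $m$ if $l=1$. The span of these one or two vectors modulo $\varpi$ is totally isotropic, so it does not contain $t$. Hence the integral vanishes.

There remains $j=l=1$. Modulo $\varpi$ there are $q^2$ isotropic lines not orthogonal to $m$. If $n$ of them are orthogonal to $t$, the integral over $m_2$ is $q^{-4}(qn-q^2)$. We have $n=q$ if $\varpi\mid\langle m,t\rangle$, and $n=q-\eta$ otherwise. Since $dm_1=q^{-2}dm$, the only contribution is $-\eta/q^2$, to $c_{11}$.

The total is $(1-\alpha\beta/q)\Bigl(\dfrac\eta q+\dfrac{(1-\eta/q)(1-\eta\alpha\beta/q)}{(1-\alpha)(1-\beta)}\Bigr)$, which is the stated value.
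\end{proof}

\subsection{Galois representations}
Let $\T$ be the $\cO$-algebra of spherical Hecke operators for $\mathrm{U}(2,2)(F_v)=\GL_4(F_v)$ at the places $v\notin S\cup Q_n$ split in $K$. We use the following known result. To a system of eigenvalues of $\T$ on cusp forms of weight $(a,b)$ and level $\bK(Q_n)$ is attached a semisimple representation $\rho:\rG_K\to\GL_4(\Qb)$ such that:
\begin{enumerate}[(a)]
\item $\rho$ is unramified outside $S\cup Q_n$, and its Frobenius polynomials are the Hecke polynomials;
\item $\rho^c\simeq\rho^*(-3)$ and $\rho$ is pure of weight $3$;
\item $\rho$ has distinct Hodge--Tate weights depending only on $(a,b)$, and above $p$ it becomes semistable over extensions depending only on $\bK$.
\end{enumerate}
Indeed, these forms generate discrete series whose parameters have gaps $a_\sigma+1$, $b-3$, $a_\sigma+1$, all at least $2$. Their base change from $\mathrm{U}(2,2)$ is therefore an isobaric sum of conjugate self-dual cuspidal representations, compatible at the split, unramified and infinite places (\cite[Cor.~5.3]{Lab} for $F\ne\Q$, and \cite{Sh} for $F=\Q$). One takes the sum of their Galois representations, as in \cite[Thm.~2.3.3]{ACC}. By (b) and (c), a character $\theta\subset\rho$ has the same Hodge--Tate weights as the constituent $(\theta^c)^{-1}(-3)$, so
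\begin{equation}\label{eq:selfdual}
\theta\theta^c=\cyc^{-3}.
\end{equation}

We also use a theorem of T.~Liu \cite{Liu}: a $p$-adic lattice is semistable if its reductions modulo all $p^m$ are quotients of semistable lattices with Hodge--Tate weights in a fixed interval.

\subsection{Zeros give Selmer classes}
For a tame character $\chi$ of $\cG_Q$ put
\[
W=(V_\pi\otimes\chi)^*=(V(\pi)\otimes\chi)^*(1),\qquad \cW=\{W,\ W\otimes\eta,\ \det W,\ \eta\det W\}.
\]
Consider the condition
\begin{equation}\tag{H}\label{H}
\Theta_Q(\pi\otimes\eta|\cdot|^{-1},\chi)\prod_{v\in S}\Bigl(P_v(W^*\otimes\eta)\prod_{W'\in\cW}P_v(W'^*(1))\Bigr)\neq0 .
\end{equation}

\begin{theorem}\label{thm:ribet}
Suppose that $\chi$ is ramified at every $\gq\in Q$ and satisfies \eqref{H}. If $\Theta_Q(\pi,\chi)=0$, then $\rH^1_f(W')\ne0$ for some $W'\in\cW$.
\end{theorem}

\begin{proof}
Note that $Q\neq\varnothing$, because $L(\pi,\frac12)\ne0$.

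\emph{Step 1: a congruence.} The algebra $\T$ acts on $\Eis(\varepsilon_nf)$ through a homomorphism $\lambda_n:\T\to\cO[\Delta_n]$. By Proposition~\ref{prop:lift} there is a form $\Phi_n$ with group ring coefficients, with the same boundary and with norm bounded independently of $n$. If $H\in\T$ kills the cusp forms, then $\lambda_n(H)\Eis(\varepsilon_nf)=H\Phi_n$. By \eqref{eq:Pbound}, $\lambda_n(H)\cP(\Eis(\varepsilon_nf))$ is then bounded independently of $H$ and $n$.

By Deligne--Ribet \cite{DR}, the group ring elements interpolating $L(\omega_\pi^{-1}\chi^{-2},1)$, with the Euler factors at $Q_n$ removed, are bounded independently of $n$; here we use that $\Delta_n$ is unramified at $p$. The functional equation gives the same for a fixed multiple of $L^{S\cup Q_n}(\omega_\pi\chi^2,0)$, on the characters whose square is ramified at all of $Q_n$. Clearing denominators in Proposition~\ref{prop:period}, we find
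\[
\lambda_n(H)\,\Theta_n(\pi\otimes\eta|\cdot|^{-1})\prod_{v\in S}P_{v,n}\prod_{\gq\in Q}(1-[\sigma_{\gq_n}]^2)\ \in\ p^{-C}\,\Theta_n(\pi)\,\Zb[\Delta_n],
\]
where $P_{v,n}$ interpolates $P_v(V_\pi\otimes\eta\chi)$.

Apply $\chi_n$. The right side tends to $0$, and by hypothesis the factors following $\lambda_n(H)$ have non-zero limits. So after decreasing $m_n$, still with $m_n\to\infty$, the map $\chi_n\lambda_n:\T\to\cO/p^{m_n}$ factors through a local component $\T_n$ of the cuspidal Hecke algebra. The ring $\T_n$ is reduced and finite flat over $\cO$.

By the formula for the Satake parameters of an induced representation, the limit of $\chi_n\lambda_n$ corresponds to the representation
\[
\rho_\infty=\theta\otimes(1\oplus W^*\oplus\det W^*),\qquad\theta\theta^c\det W^*=\cyc^{-3},
\]
of $\cG_K=\ker\eta\subset\cG_Q$, where $\theta=(\kappa^c\chi)^{-1}$. Put $\theta_1=\theta\det W^*$.

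\emph{Step 2: a limit algebra.} Let $A_n\subset\prod M_4(\Qb)$ be the $\T_n$-algebra generated by the image of $\rG_K$ in the representations attached to the points of $\T_n$. The residual representation does not depend on $n$, so a fixed open subgroup of $\rG_K$ has pro-$p$ image. Since $|Q_n|$ is bounded, class field theory bounds the number of topological generators of the image. Each group element is integral of degree $4$ over $\T_n$, and $A_n$ satisfies the polynomial identities of $M_4$. By Shirshov's height theorem, $A_n$ has a bounded number of generators as a $\T_n$-module.

Let $A_\infty$ be the inverse limit over $m$ of the ultraproducts of the rings $A_n\otimes_{\T_n}\cO/p^m$. It is a finite $\cO$-algebra spanned by the image of $\cG_K$. Put $A=A_\infty[1/p]$. By (c) and Liu's theorem, $A$ is de Rham above $p$ as a left $\cG_K$-module.

The traces $A_n\to\T_n$ give a trace on $A$ which extends that of $\rho_\infty$ and satisfies the Cayley--Hamilton identity. As $\rho_\infty$ is semisimple, it factors through $A$, and its kernel is a nil ideal. So the simple $A$-modules are $\theta$, $\theta\otimes W^*$ and $\theta_1$.

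\emph{Step 3: a non-split extension.} Choose $\gamma\in\cG_Q\setminus\cG_K$ whose eigenvalues $u_1,u_2$ on $W^*$ satisfy $u_1^2\neq1$, $u_2^2\neq1$ and $(u_1u_2)^2\neq1$. This can be arranged by multiplying by a power of some $\sigma_\gq$. The condition is open, so we may take $\gamma$ to be a sequence of elements of $\rG_F$. Put $g=\gamma^2$. Then $t_\infty=\theta_1(g)$ is a simple eigenvalue of $\rho_\infty(g)$, and $t_\infty^2\ne\cyc(\gamma)^{-6}$.

Let $\phi\in\T_n[X]$ be the characteristic polynomial of $g$. Put $\T_n'=\T_n[t]/\phi(t)$, write $\phi(X)=(X-t)\phi_1(X)$, and set
\[
A_n'=A_n\otimes_{\T_n}\T_n',\qquad M_n=A_n'/\bigl(A_n'(g-t)+\phi_1(g)A_n'\bigr),\qquad d_n=\phi_1(t)\bigl(t^2-\cyc(\gamma)^{-6}\bigr).
\]
Where $\phi_1(t)$ is invertible, $\iota=\phi_1(g)/\phi_1(t)$ is an idempotent and $M_n=(1-\iota)A_n'\iota$. Suppose that $d_n\neq0$ at a $\Qb$-point of $\T_n'$. By \eqref{eq:selfdual}, the $t$-eigenline of $g$ is not stable under $\rG_K$. Hence the fibre of $M_n$ at that point is non-zero.

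It follows that every element of $d_n\mathrm{Fitt}_0(M_n)$ is nilpotent. Its fourth power vanishes, because $\T_n'$ is free of rank $4$ over a reduced ring. Map $\T_n'$ to $\cO/p^m$ by $t\mapsto t_\infty$. The image of $d_n$ has bounded valuation, so the image of $\mathrm{Fitt}_0(M_n)$ has valuation at least $m/4-C$ for almost all $n$. Letting $m\to\infty$, the limit of the $M_n$ is a finitely generated $\cO$-module with zero Fitting ideal. Thus $(1-\iota)A\iota\neq0$.

Now $A\iota$ is the projective cover of $\theta_1$, and we have shown that it has a composition factor other than $\theta_1$. So there is an $A$-module which is a non-split extension of $\theta_1$ by $\theta\otimes W^*$ or by $\theta$. It gives a non-zero de Rham class in $\rH^1(\cG_K,W)$ or in $\rH^1(\cG_K,\det W)$. By Shapiro's lemma we get a non-zero de Rham class in $\rH^1(\cG_Q,W')$ for some $W'\in\cW$. It lies in $\rH^1_f$ at $S$ by \eqref{H}. At $Q$ the local cohomology vanishes, since $\chi^2$ is ramified there.
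\end{proof}

\section{Vanishing of Selmer groups}

We now obtain the converse implication, for $W$ alone. Fix an element of $\rG_F$ which is generic for $V_\pi$ and fixes the $p$-power roots of all units (Lemma~\ref{lem:kummer}(i)). Let $\lambda_\pi\ne0$ be the $p$-adic logarithm of one of its eigenvalues.

\begin{theorem}\label{thm:vanish}
Suppose that $\chi=\exp\xi_0$ is ramified at every $\gq\in Q$ and satisfies \eqref{H}, and that $t_{\gq_0}(\xi_0)\in\Q_p^\times\lambda_\pi$ for some $\gq_0\in Q$. If $\Theta_Q(\pi,\chi)\ne0$, then $\rH^1_f(W)=\rH^1_f(V(\pi)\otimes\chi)=0$.
\end{theorem}

\begin{proof}
Since $\pi$ is critical, the Greenberg--Wiles formula shows that the two groups have the same dimension $m$. Suppose $m>0$.

\emph{Step 1: primes which detect the Selmer groups.} There is $\tau\in\cG$ which fixes the $p$-power roots of all units of $F$, satisfies $\eta(\tau)=-1$, and has eigenvalues $1$ and $u$ on $W$, with $u$ not a root of unity. To find it, start from a power of the element defining $\lambda_\pi$. Use inertia at $Q$ to make its value under $\chi$ trivial, and then inertia at $\gq_0$ to make one eigenvalue $1$. Finally, use inertia at a place ramified in $K$ to adjust $\eta$. The element $\tau$ is generic for the three members of $\cW$ other than $W$.

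Let $\alpha\in\rH^1_f(W)$ and $\beta\in\rH^1_f(W^*(1))$ be non-zero. By Lemma~\ref{lem:kummer}(ii), the class of $\alpha(\tau g)$ in $W/(\tau-1)W$ is a non-constant affine function of $g\in\cN_W\cap\ker\eta$, and likewise for $\beta$. So both classes have non-zero localization at some auxiliary prime with Frobenius $\tau g$. By induction we get a set $R$ of $m$ such primes for which both Selmer groups map isomorphically onto the sums of their unramified local cohomology groups at $R$. By (G2), removing the local conditions at $R$ does not enlarge $\rH^1_f(W)$.

\emph{Step 2: the family.} Each $\gr\in R$ splits in the Kummer extension of the units, so some element of $\Xi_{\{\gr\}}$ is ramified at $\gr$. The sum of the members of $\cW$ is admissible, as $\sigma_{\gq_0}$ is generic. Add primes generic for this sum, using Lemma~\ref{lem:kummer}(iii), so that the $T_v$ for $v\in S\cup R$ can be prescribed freely. Then add three more by applying Lemma~\ref{lem:heis} to each $W'\ne W$ in $\cW$. Its hypothesis on dimensions follows from the Greenberg--Wiles formula: $W\otimes\eta$ is critical, and the two characters have zero tangent space at $p$.

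Let $Q'$ be the resulting set of primes. Let $\Xi\subset\Xi_{Q'}\otimes L$ be the subspace where $T_v=0$ for all $v\in S$. On $\Xi$ the $2m$ linear forms $t_\gr,T_\gr$ are independent. We work near $0\in\Xi$ with the function
\[
f(\xi)=\Theta_{Q'}(\pi,\chi\exp\xi).
\]
The Euler factor at $\gr$ is a unit times $T_\gr$. So \eqref{eq:euler} gives
\begin{equation}\label{eq:f}
f\in\bigcap_{\gr\in R}(t_\gr,T_\gr)=\prod_{\gr\in R}(t_\gr,T_\gr),\qquad
f\big|_{\{t_\gr=0\ \forall\gr\}}=\text{unit}\cdot\prod_{\gr\in R}T_\gr .
\end{equation}

For $W'\in\cW$, let $Z(W')$ be the closed set of $\xi$ where the corresponding twist of $W'$ has a non-zero Selmer group, with the condition $\rH^1_f$ at $S$ and no condition at $Q'$. Suppose that $f(\xi)=0$ and all $t_\gr(\xi)\ne0$. Discard from $Q'$ the primes at which $\chi\exp\xi$ is unramified; they are generic. By \eqref{eq:euler}, the hypotheses of Theorem~\ref{thm:ribet} then hold, so $\xi$ lies in some $Z(W')$.

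By \eqref{eq:f}, no component of $\{f=0\}$ through $0$ lies in a hyperplane $t_\gr=0$, and each component contains the germ of $\{t_\gr=T_\gr=0\ \forall\gr\}$. This subspace contains the three lines given by Lemma~\ref{lem:heis}. Hence no component lies in $Z(W')$ for $W'\neq W$. We conclude that $\{f=0\}\subset Z(W)$.

\emph{Step 3: a contradiction.} Choose $\xi',\xi''\in\Xi$ with $t_\gr(\xi')=1$, $t_\gr(\xi'')=0$ and $T_\gr(\xi'')=1$ for all $\gr$. By \eqref{eq:f}, $f$ has order $m$ on their span and also on the line through $\xi''$. So $\{f=0\}$ contains an arc with tangent direction $\zeta=\xi'+c\xi''$ for some $c$.

By \eqref{eq:arc}, some non-zero $\alpha\in\rH^1_f(W)$ extends to first order in the direction $\zeta$. Hence $\zeta\cup\alpha=0$ in $\rH^2(F_\gr,W)\simeq W/(\tau-1)W$ for every $\gr\in R$. Since $\alpha$ is unramified at $\gr$, this cup product is $\pm t_\gr(\zeta)\alpha(\Frob_\gr)$. So $\alpha$ is locally trivial at every $\gr\in R$, which contradicts the choice of $R$.
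\end{proof}

\part{The Trivial Zero Conjecture}

We return to the setting of \S\ref{ss:family}. For a tangent vector $\zeta$ to $\cX_Q$ at $x$, let $\dot\delta_{i,v}(\zeta)\in\Hom(F_v^\times,L)$ be the logarithmic derivative of $\delta_{i,v}$ along $\zeta$. Put $\log_v=\log_p\circ\Nm_{F_v/\Q_p}$. Along the cyclotomic direction $\zeta_{\mathrm{cyc}}=\partial/\partial s$, both derivatives equal $\log_v$. Along a tame direction $\xi$, both equal $T_v(\xi)\ord_v$.

\section{Arithmetic $\sL$-invariants}\label{s:Linv}

Suppose first that $\sw_0=0$. For $v\in E$ the representation $\pi_{x,v}$ is the Steinberg representation. Let $\sL_v$ be the trace of the Fontaine--Mazur invariant of $V$ at $v$, divided by the ramification index of $v$, as in \cite[Def.~5.3]{BDJ}. We use the following local formula of Colmez and Zhang (\cite[Thm.~1.1]{Zh}; see \cite[Prop.~5.2]{BDJ}). If $\zeta_0$ is the tangent vector to $\cU$ with $dk'_\sigma=1$ for all $\sigma$ and $d\sw_y=-1$, then
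\begin{equation}\label{eq:CGS}
\dot\delta_{1,v}(\zeta_0)=-\tfrac12\sL_v\ord_v,\qquad\dot\delta_{2,v}(\zeta_0)=\tfrac12\sL_v\ord_v-\log_v .
\end{equation}
The second equality follows from the first by considering the determinant.

Suppose next that $\sw_0=\pm1$. If $\sw_0=1$, put $V_z^\sharp=V_z$ and $\delta_v=\delta_{1,v}$. If $\sw_0=-1$, put $V_z^\sharp=V_z^*(1)$ and $\delta_v=\delta_{2,v}^{-1}\cyc$. In both cases $V^\sharp=V_x^\sharp$ has weight $-2$, and $\cR(\delta_v)$ is the submodule in its triangulation.

By \eqref{eq:delta}, a place $v$ lies in $E$ exactly when $\delta_v=|\cdot|\prod\sigma^{m_\sigma}$ at $x$, with all $m_\sigma\ge1$. We recall the cohomology of rank one modules \cite[Prop.~6.2.8]{KPX}. At $x$, the quotient in the triangulation has $\rH^0=\rH^2=0$, so $\rH^1(\cR(\delta_v))$ injects into $\rH^1(F_v,V^\sharp)$. For $v\notin E$ its image is $\rH^1_f$. For $v\in E$ it has dimension $[F_v:\Q_p]+1$, the space $\rH^2(\cR(\delta_v))$ is a line, and $\rH^1_f(F_v,V^\sharp)$ is the kernel of the cup product with $\ord_v$.

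Let $\Sel(z)$ be the Selmer group of $V_z^\sharp$ with the condition $\rH^1(\cR(\delta_v))$ at $v\in S_p$ and the zero condition at the other places of $S\cup Q$. By purity, the unramified cohomology of $V^\sharp$ away from $p$ vanishes. So the kernel of
\begin{equation}\label{eq:ord}
\Sel(x)\longrightarrow\bigoplus_{v\in E}\rH^2(\cR(\delta_v)),\qquad u\longmapsto(u_v\cup\ord_v)_v,
\end{equation}
is $\rH^1_f(F,V^\sharp)$. The Greenberg--Wiles formula gives $\dim\Sel(x)\ge e$. Hence \eqref{eq:ord} is an isomorphism as soon as $\rH^1_f(F,V^\sharp)=0$.

\begin{definition}\label{def:L}
If $\sw_0=0$, put $\sL(V,D)=\prod_{v\in E}\sL_v$. If $\sw_0=\pm1$ and $\rH^1_f(F,V^\sharp)=0$, choose a basis $u_1,\dots,u_e$ of $\Sel(x)$ and put
\[
\sL(V,D)=\sw_0^{\,e}\cdot\frac{\det(u_{i,v}\cup\log_v)_{i,v}}{\det(u_{i,v}\cup\ord_v)_{i,v}}.
\]
\end{definition}

The second expression is Benois's invariant \cite{Be1,Be2}, written with cup products. The sign reflects its behaviour under duality. As in \cite{BDJ}, we normalize it with $\ord_v$ rather than $\ord_p\circ\Nm_{F_v/\Q_p}$. It therefore differs from the invariant of $\mathrm{Ind}_F^\Q V$ by the product of the residue degrees of the places in $E$.

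\section{Proof of the Main Theorem}

By Lemma~\ref{lem:kummer}(iii), for each $v\in S$ we can choose a prime $\gq_v$ generic for $V$ and $\xi_v\in\Xi_{\{\gq_v\}}\otimes\Q_p$, with $T_v(\xi_v)=1$ and $T_{v'}(\xi_v)=0$ for the other $v'\in S$. We take $Q$ to contain these primes, and all primes of $Q$ will be generic for $V$. Thus $c_Q=\prod_{\gq\in Q}(-P_\gq(V))$ is non-zero. Put $L^+=\cE^+(V,D)L(V,0)/\Omega_V$.

Let $\LL_e$ be the part of degree $e$ in the Taylor expansion of $\LL$ at $x$. By Proposition~\ref{prop:LL}(iii), for every tame direction $\xi$,
\begin{equation}\label{eq:tame}
\LL_e(\xi)=c_Q\,L^+\prod_{v\in E}(\pm T_v(\xi)),
\end{equation}
where the sign is $-$ if $\sw_0=-1$ and $+$ otherwise. By Proposition~\ref{prop:LL}(i), the conjecture follows once we show that $\LL$ has order at least $e$ at $x$ and that $\LL_e(\zeta_{\mathrm{cyc}})=c_Q\sL(V,D)L^+$.

\subsection{The central point}

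\begin{theorem}\label{thm:central}
If $\sw_0=0$, then $L_p(V,D,s)$ has order at least $e$ at $s=0$ and \eqref{eq:main} holds.
\end{theorem}

\begin{proof}
For $v\in E$ and $i=1,2$, let $Z_{i,v}\subset\cX_Q$ be the locus where $\delta_{i,v}$ equals its value at $x$, and let $J_{i,v}$ be its ideal. It is generated by the functions $k'_\sigma-k_\sigma\pm\sw_y$ for $\sigma\in\Sigma_v$, with the sign $+$ for $i=1$, together with one function of the form $T_v+(\text{function of }y)$. For fixed $i$ and varying $v$, all these generators form part of a coordinate system.

We claim that $\LL$ vanishes on $Z_{i,v}$. Consider its points with $y$ classical and $\pi_y$ critical, taking $\sw_y\ll0$ if $i=1$ and $\sw_y\gg0$ if $i=2$. They are Zariski dense. The valuations of $\delta_{1,v}(\varpi_v)$ and $\delta_{2,v}(\varpi_v)$ are constant, so \eqref{eq:delta} shows that $\nu_{y,v}^2\neq\omega_{y,v}$ at these points. Thus $\pi_{y,v}$ is a principal series. Since $\nu_{x,v}=\omega_{x,v}=1$, the same formula shows that $\cE_{i,v}$ vanishes at these points. The claim follows from Proposition~\ref{prop:LL}(ii).

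Hence $\LL\in\bigcap_vJ_{i,v}=\prod_vJ_{i,v}$ for $i=1,2$. So $\LL$ has order at least $e$. Moreover, for each $i$, the value $\LL_e(\zeta)$ depends only on $(\dot\delta_{i,v}(\zeta))_{v\in E}$. Put
\[
\xi=\sum_{v\in E}\sL_v\xi_v,\qquad\zeta_1=\zeta_0+\tfrac12\xi,\qquad\zeta_2=\zeta_1+\zeta_{\mathrm{cyc}}-\xi .
\]
By \eqref{eq:CGS}, $\dot\delta_{i,v}(\zeta_i)=0$ for all $v\in E$ and $i=1,2$. Therefore
\[
\LL_e(\zeta_{\mathrm{cyc}})=\LL_e(\zeta_{\mathrm{cyc}}+\zeta_1)=\LL_e(\zeta_{\mathrm{cyc}}+\zeta_1-\zeta_2)=\LL_e(\xi),
\]
and \eqref{eq:tame} finishes the proof.
\end{proof}

\subsection{The near-central points}

\begin{theorem}\label{thm:near}
If $\sw_0=\pm1$, then $\rH^1_f(F,V)=\rH^1_f(F,V^*(1))=0$, the function $L_p(V,D,s)$ has order at least $e$ at $s=0$, and \eqref{eq:main} holds with $L(V,0)\ne0$.
\end{theorem}

\begin{proof}
Let $Q$ consist of the primes $\gq_v$ and one more prime, given by Lemma~\ref{lem:heis} for $V^\sharp$. The tame coordinates on $\cX_Q$ are $(T_v)_{v\in S}$ and the parameter $u$ of that lemma. We work in the local ring of analytic functions at $x$, which is factorial. Let $\cX_0$ be the subspace $y=x$.

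\emph{Step 1: the algebraic function.} The Selmer complex computing $\Sel(z)$ has Euler characteristic $0$ and cohomology only in degrees $1$ and $2$. By (G4) it is given near $x$ by a square matrix. Let $\LL^{\alg}$ be the determinant of this matrix.

On $\cX_0$, the character $\delta_v$ depends only on $T_v$. For $v\in E$, the $\rH^2$ of $\cR(\delta_v)$ over the $T_v$-disc is the quotient of the structure sheaf by $T_v$. Its $\rH^1$ is free, with fibre $\rH^1_f$ at every point, including $T_v=0$. Using this free module as the local condition gives a second square matrix, whose kernel at $z\in\cX_0$ is $\rH^1_f(V_z^\sharp)$. Its determinant $\LL^f$ satisfies
\begin{equation}\label{eq:Lf}
\LL^{\alg}|_{\cX_0}=\text{unit}\cdot\LL^f\prod_{v\in E}T_v .
\end{equation}
By Lemma~\ref{lem:heis}, $\LL^f$ does not vanish identically on the $u$-axis.

\emph{Step 2: the analytic functions on $\cX_0$.} Put
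\[
\LL''(z)=\LL'(z)\prod_{v\in S\setminus S_p}\det\bigl(1-\Frob_v\mid V_z^\sharp(-1)\otimes\eta\bigr),
\]
for any fixed lifts of Frobenius. The complex $L$-values which occur in $\LL$ and $\LL'$ at $x$ lie on the edges of the critical strip. They are non-zero by \cite{JS} and the functional equation.

For $v\in E$, no Euler factor of $\LL'$ at $v$ vanishes at $x$. Indeed, if $\sw_0=1$ then $\nu_{x,v}=1$, and such a vanishing would mean that the other character $\omega_{x,v}\nu_{x,v}^{-1}|\cdot|^{-1}$ of the Weil--Deligne representation is also trivial. This is excluded because $\widetilde\pi$ is regular. The case $\sw_0=-1$ is dual. So Proposition~\ref{prop:LL} gives
\begin{equation}\label{eq:slice}
\LL|_{\cX_0}=\text{unit}\cdot\prod_{v\in E}T_v,\qquad\LL''|_{\cX_0}=\text{unit}\cdot\prod_{v\in S\setminus E}T_v^{n_v}\quad\text{with }n_v\ge0 .
\end{equation}

\emph{Step 3: $\LL^{\alg}$ divides a power of $\LL\LL''$.} For classical $y$ let $\pi_y^\sharp=\pi_y$ if $\sw_0=1$, and $\pi_y^\sharp=\pi_y^\vee$ otherwise. Let $\cY$ be the set of classical $y$ for which $\pi_y^\sharp$ satisfies \eqref{eq:weights} with all $a_\sigma$ large. The conductors are bounded on $\cU$, and $(a,b)$ are affine coordinates on $\cU$. So $\cY$ is Zariski dense in every neighbourhood of $x$.

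For $y\in\cY$, formula \eqref{eq:delta} shows that the Frobenius eigenvalues of $V_y$ above $p$ have valuations far from $0$. Hence $\Sel(z)=\rH^1_f(V_z^\sharp)$ for $z=(y,\xi)$, and the factors above $p$ in \eqref{H} are non-zero. Away from $p$, the factors $P_v(W'^*(1))$ in \eqref{H} are non-zero near $x$, because at $x$ the representations $W'^*(1)$ have weight $-2$. The remaining factors in \eqref{H} are non-zero wherever $\LL''$ is.

Fix $v_1\in S\setminus S_p$. Let $z=(y,\xi)$ be near $x$, with
\begin{equation}\label{eq:dense}
y\in\cY,\qquad T_{v_1}(\xi)\in\Q_p^\times\lambda_{\pi_y^\sharp},
\end{equation}
and suppose that $\LL(z)\LL''(z)\ne0$. Discard from $Q$ the primes at which $\xi$ is unramified. By \eqref{eq:euler}, and by \eqref{eq:fe} if $\sw_0=-1$, Theorem~\ref{thm:vanish} applies to $\pi_y^\sharp$ and $\exp(\sw_0\xi)$. It gives $\Sel(z)=0$, that is, $\LL^{\alg}(z)\ne0$.

By Step 1, $\LL^{\alg}$ is not identically zero on $\cX_0\cap\{T_{v_1}=0\}$. By Weierstrass preparation, its zero locus is finite flat over a polydisc whose coordinates are $y$, $T_{v_1}$ and some further tame coordinates. Multiplication by $\LL\LL''$ on this locus is nilpotent above every point satisfying \eqref{eq:dense}. These points are Zariski dense in the polydisc. So the characteristic polynomial of this multiplication is a power of the variable, which proves the assertion.

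\emph{Step 4: comparison.} By Step 3, \eqref{eq:Lf} and \eqref{eq:slice}, $\LL^f$ is a unit times a monomial in the $T_v$. Since it does not vanish on the $u$-axis, it is a unit. Thus $\rH^1_f(F,V^\sharp)=0$, and the dual Selmer group vanishes by the Greenberg--Wiles formula.

Now $\LL^{\alg}|_{\cX_0}$ is a unit times $\prod_{v\in E}T_v$. So $\LL^{\alg}$ is squarefree, and by \eqref{eq:slice} it is prime to $\LL''$. By Step 3 it divides $\LL$. Restricting to $\cX_0$ shows that the quotient is a unit:
\[
\LL=\text{unit}\cdot\LL^{\alg}.
\]

\emph{Step 5: the leading term.} Since \eqref{eq:ord} is an isomorphism, we may take the matrix of Step 1 to be of size $e$ and to vanish at $x$. Its derivative along $\zeta$ is the Bockstein map from $\rH^1$ to $\rH^2$ of the Selmer complex at $x$. Followed by localization to $\bigoplus_{v\in E}\rH^2(\cR(\delta_v))$, this map is $u\mapsto(u_v\cup\dot\delta_v(\zeta))_v$, up to sign. Taking $\zeta=\sum_{v\in E}\xi_v$ shows that the localization is an isomorphism. Hence $\LL$ has order $e$ at $x$, and for some constant $c\ne0$,
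\[
\LL_e(\zeta)=c\cdot\det\bigl(u_{i,v}\cup\dot\delta_v(\zeta)\bigr)_{i,v}.
\]
We have $\dot\delta_v(\zeta_{\mathrm{cyc}})=\sw_0\log_v$ and $\dot\delta_v(\sum_{v'\in E}\xi_{v'})=\sw_0\ord_v$. With \eqref{eq:tame} this gives
\[
\LL_e(\zeta_{\mathrm{cyc}})=\frac{\det(u_{i,v}\cup\log_v)}{\det(u_{i,v}\cup\ord_v)}\cdot\sw_0^{\,e}\,c_Q\,L^+=c_Q\,\sL(V,D)\,L^+ .\qedhere
\]
\end{proof}

\begin{thebibliography}{BBDS}
\small
\bibitem[ACC]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le Hung, J.~Newton, P.~Scholze, R.~Taylor, J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem[BDJ]{BDJ} D.~Barrera, M.~Dimitrov, A.~Jorza, \emph{$p$-adic $L$-functions of Hilbert cusp forms and the trivial zero conjecture}, J. Eur. Math. Soc. 24 (2022); arXiv:1709.08105.
\bibitem[BC]{BC} J.~Bella\"iche, G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
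\bibitem[Be1]{Be1} D.~Benois, \emph{A generalization of Greenberg's $\mathcal L$-invariant}, Amer. J. Math. 133 (2011).
\bibitem[Be2]{Be2} D.~Benois, \emph{Trivial zeros of $p$-adic $L$-functions at near-central points}, J. Inst. Math. Jussieu 13 (2014).
\bibitem[BBDS]{BBDS} D.~Bullach, D.~Burns, A.~Daoud, S.~Seo, \emph{Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems}, preprint (2021).
\bibitem[Bu]{Bu} D.~Burns, \emph{On derivatives of $p$-adic $L$-series at $s=0$}, J. reine angew. Math. 762 (2020).
\bibitem[DDP]{DDP} S.~Dasgupta, H.~Darmon, R.~Pollack, \emph{Hilbert modular forms and the Gross--Stark conjecture}, Ann. of Math. 174 (2011).
\bibitem[DKV]{DKV} S.~Dasgupta, M.~Kakde, K.~Ventullo, \emph{On the Gross--Stark conjecture}, Ann. of Math. 188 (2018).
\bibitem[DR]{DR} P.~Deligne, K.~Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).
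\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[Fu]{Fu} T.~Fujita, \emph{Vanishing theorems for semipositive line bundles}, Lecture Notes in Math. 1016 (1983).
\bibitem[GP]{GP} L.~Gehrmann, M.~R.~Pati, \emph{$L$-invariants for cohomological representations of $\mathrm{PGL}(2)$ over arbitrary number fields}, arXiv:2109.14949.
\bibitem[GPR]{GPR} D.~Ginzburg, I.~Piatetski-Shapiro, S.~Rallis, \emph{$L$-functions for the orthogonal group}, Mem. Amer. Math. Soc. 611 (1997).
\bibitem[Gr]{Gr} R.~Greenberg, \emph{Trivial zeros of $p$-adic $L$-functions}, Contemp. Math. 165 (1994).
\bibitem[GS]{GS} R.~Greenberg, G.~Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. 111 (1993).
\bibitem[JS]{JS} H.~Jacquet, J.~Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. 38 (1976).
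\bibitem[JZ]{JZ} D.~Jiang, L.~Zhang, \emph{A product of tensor product $L$-functions of quasi-split classical groups of Hermitian type}, Geom. Funct. Anal. 24 (2014).
\bibitem[Ka]{Ka} K.~Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.
\bibitem[KT]{KT} H.~Katsurada, N.~Takeda, \emph{Harder's conjecture and Hermitian automorphic forms}, arXiv:2606.30063.
\bibitem[KPX]{KPX} K.~Kedlaya, J.~Pottharst, L.~Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem[Lab]{Lab} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011.
\bibitem[Lan]{Lan} K.-W.~Lan, \emph{Comparison between analytic and algebraic constructions of toroidal compactifications of PEL-type Shimura varieties}, J. reine angew. Math. 664 (2012).
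\bibitem[Li]{Li} R.~Liu, \emph{Triangulation of refined families}, Comment. Math. Helv. 90 (2015).
\bibitem[Liu]{Liu} T.~Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem[LZ]{LZ} D.~Loeffler, S.~L.~Zerbes, \emph{Ultra-Kolyvagin systems and non-ordinary Selmer groups}, arXiv:2511.08793.
\bibitem[MR]{MR} B.~Mazur, K.~Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. 799 (2004).
\bibitem[MTT]{MTT} B.~Mazur, J.~Tate, J.~Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. 84 (1986).
\bibitem[Mo]{Mo} C.~P.~Mok, \emph{The exceptional zero conjecture for Hilbert modular forms}, Compos. Math. 145 (2009).
\bibitem[Po]{Po} J.~Pottharst, \emph{Analytic families of finite-slope Selmer groups}, Algebra Number Theory 7 (2013).
\bibitem[Sh]{Sh} S.~W.~Shin, \emph{On the cohomological base change for unitary similitude groups}, appendix to a paper of W.~Goldring, Compos. Math. 150 (2014).
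\bibitem[SU]{SU} C.~Skinner, E.~Urban, \emph{The Iwasawa main conjectures for $\GL_2$}, Invent. Math. 195 (2014).
\bibitem[Sp]{Sp} M.~Spie\ss, \emph{On special zeros of $p$-adic $L$-functions of Hilbert modular forms}, Invent. Math. 196 (2014).
\bibitem[Sw]{Sw} N.~Sweeting, \emph{Kolyvagin's conjecture, bipartite Euler systems, and higher congruences of modular forms}, arXiv:2012.11771.
\bibitem[Ur]{Ur} E.~Urban, \emph{On Euler systems for adjoint Hilbert modular Galois representations}, J. Th\'eor. Nombres Bordeaux 33 (2021).
\bibitem[Zh]{Zh} Y.~Zhang, \emph{$\mathcal L$-invariants and logarithm derivatives of eigenvalues of Frobenius}, Sci. China Math. 57 (2014).
\end{thebibliography}

\end{document}
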